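\documentclass[a4paper,12pt,reqno]{amsart}

\numberwithin{equation}{section}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Cl}{Cl}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cG}{\mathcal{G}}
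\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Tate--Shafarevich groups of families of elliptic curves]{Tate--Shafarevich groups of families of elliptic curves with an $\ell$-isogeny}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $\ell\in\{5,7\}$, we order all elliptic curves over $\Q$ with a rational $\ell$-isogeny by naive height, and show that $100\%$ of them are isogenous to a curve whose Tate--Shafarevich group is larger than any given bound. The $\ell$-torsion of this group is large for a positive proportion of the curves, and its average size grows at least like a power of the logarithm of the height. The proofs rest on an equidistribution result for the Cassels--Tate pairing, valid for quadratic twists as short as any power of the conductor.
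\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
For fixed $n$, the group $\Sh(E/\Q)[n]$ is expected to have a limiting distribution as $E$ runs over all elliptic curves over $\Q$~\cite{BKLPR}. In particular it should rarely be large. It is nonetheless known to be unbounded when $n$ is one of the primes $2,3,5,7,13$, by work of B\"olling~\cite{Bolling}, Cassels~\cite{Cassels6}, Fisher~\cite{Fisher} and Matsuno~\cite{Matsuno}. These are the primes $\ell$ for which $X_0(\ell)$ has genus $0$.

Among curves with an isogeny $\phi:E\to E'$ of degree $\ell$, large Selmer groups are common. Put
\[
r_\phi(E)\coloneqq\dim_{\F_\ell}\Sel_\phi(E/\Q)-\dim_{\F_\ell}\Sel_{\hat\phi}(E'/\Q).
\]
By a formula of Cassels, this is essentially the logarithm of a ratio of Tamagawa numbers. Klagsbrun and Lemke Oliver~\cite{KLO} proved a central limit theorem for $r_\phi$ when $\ell=2$. Chan and Verzobio~\cite{CV} did so for many families with $\ell\in\{2,3,5,7,13\}$, and bounded the moments of $\ell^{r_\phi}$ from below. Koymans and Smith~\cite{KS} conjecture that Tamagawa ratios account for all unbounded Selmer moments in geometric families.

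One expects these large Selmer groups to come from $\Sh$ and not from rational points. To prove this, one has to bound the rank for most members of the family. For curves with a point of order $2$ or $3$, such bounds come from the geometry of numbers~\cite{BH}. They are also known for the quadratic twists of a fixed curve~\cite{SmithGoldfeld}, and for many other families in which a torsion module is constant~\cite{KPS,KS}. The family of all curves with a $5$-isogeny or a $7$-isogeny is of neither kind. The twists of any one curve have density $0$ in it, and both the $2$-descent and the $\ell$-descent involve class groups of number fields that vary with the curve.

In this paper, we show that $\Sh$ is large in almost every isogeny class in these two families. For $\ell\in\{5,7\}$, let $\cS$ be the family of all elliptic curves over $\Q$ with a rational $\ell$-isogeny $\phi:E\to E'$, where a curve is counted once for each such isogeny. Write $\cS(N)$ for the members of naive height at most $N$, and $\Phi$ for the distribution function of a standard Gaussian. From now on we drop the base field $\Q$ from the notation.

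\begin{theorem}\label{theorem:main}
Let $\ell\in\{5,7\}$. Then all of the following hold as $N\to\infty$.
\begin{enumerate}
\item\label{Mall} For every $z>0$, the proportion of $E\in\cS(N)$ with
\[
\max\left\{|\Sh(E)[2\ell]|,\ |\Sh(E')[2\ell]|\right\}\geq \ell^{z\sqrt{\log\log N}}
\]
is at least $2(1-\Phi(z))-o(1)$. The proportion for which $|\Sh(E)[2\ell]|$ itself satisfies this bound is at least $1-\Phi(z)-o(1)$.
\item\label{Mpos} For every $z>0$,
\[
\left|\left\{E\in\cS(N):\dim_{\F_\ell}\Sh(E)[\ell]\geq z\sqrt{\log\log N}\right\}\right|\gg_z|\cS(N)|.
\]
\item\label{Mav} For every $k>0$,
\[
\sum_{E\in\cS(N)}|\Sh(E)[\ell]|^k\geq|\cS(N)|(\log N)^{\rho(k)-o(1)},
\]
where $\rho(k)\coloneqq\frac12(\ell^k+\ell^{-k})-1$.
\end{enumerate}
In particular, for any fixed $B$, $100\%$ of the curves in $\cS$ are isogenous to a curve with $|\Sh[2\ell]|\geq B$.
\end{theorem}

The last assertion follows by letting $z\to0$ in~\eqref{Mall}. We have $\rho(1)=8/5$ for $\ell=5$ and $\rho(1)=18/7$ for $\ell=7$. The latter is the exponent found for the Selmer ratio in a one-parameter subfamily in~\cite[Table~5]{CV}. A version of the theorem for $\ell=13$ is given in Section~\ref{subsec:13}. We never assume that $\Sh$ is finite.

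The prime $2$ appears in~\eqref{Mall} because our control of the rank takes the form of an alternative: either the rank is bounded, or $\Sh[2]$ is as large as a power of the height.

\begin{theorem}\label{theorem:rank}
Let $\ell\in\{5,7\}$. As $N\to\infty$, the distribution of $r_\phi(E)/\sqrt{\log\log N}$ on $\cS(N)$ tends to a standard Gaussian. Moreover, for every integer $r\geq1$ and every $\epsilon>0$, there is $\delta>0$ such that
\[
\limsup_{N\to\infty}\frac{\left|\left\{E\in\cS(N):\rank E\geq r,\ |\Sh(E)[2]|<N^\delta\right\}\right|}{|\cS(N)|}\leq\frac{2}{2^r-1}+\epsilon.
\]
\end{theorem}

It is conjectured that $|\Cl(K)[2]|\ll_\epsilon|\mathrm{Disc}(K)|^\epsilon$ for cubic fields $K$; see~\cite{BS}. By $2$-descent, this would give $|\Sh(E)[2]|<N^\delta$ throughout $\cS(N)$ for large $N$. Under this conjecture, Theorem~\ref{theorem:rank} and Lemma~\ref{lemma:sha} therefore show that the rank is bounded in probability, and that
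\[
s_\phi(E)\coloneqq\dim_{\F_\ell}\Sh(E)[\phi]-\dim_{\F_\ell}\Sh(E')[\hat\phi]
\]
obeys the same central limit theorem as $r_\phi(E)$. We are not able to prove this unconditionally, or to replace $2\ell$ by $\ell$ in~\eqref{Mall}. Our method also needs the family to be closed under quadratic twists, and it says nothing about $\Sh[\ell]$ for $\ell=11$ or $\ell\geq17$.

A typical member of $\cS(N)$ is a twist $E_t^d$, where $t$ is a point of $X_0(\ell)$, and where $|d|$ and the height of $t$ are both powers of $N$. The exponent of $|d|$ can be arbitrarily small. We thus need to bound the ranks of twists that are much shorter than the conductor, without knowing that $\Sel_2(E_t)$ is small. This is done in Theorem~\ref{theorem:twists}, which does not involve isogenies. It applies to every curve with surjective mod $2$ representation whose discriminant avoids a very sparse set of square classes.

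The idea is to make no attempt at bounding the $2$-Selmer group, and to show instead that the Cassels--Tate pairing on it is close to non-degenerate. Most $d$ have a large prime factor $q$ whose Frobenius has order $3$ on $E_t[2]$. As in~\cite{MR}, we can vary $q$ without changing the $2$-Selmer group. The pairing between two Selmer elements does change, by the trace of $\Frob_q$ in a four-dimensional Artin representation. This representation remembers both the $2$-division field and the plane spanned by the two elements. One application of the large sieve therefore deals with all curves and all pairs of Selmer elements together. It shows that the pairing has a small kernel on any prescribed subspace whose size is a small power of $N$. If the whole Selmer group is that small, the rank is bounded. If not, $\Sh[2]$ is large.

The variation of the Cassels--Tate pairing under quadratic twists is due to Smith~\cite{SmithGov} and Morgan~\cite{Morgan}. We include a proof of the form that we need. Large sieve inequalities for Galois and automorphic representations, combined with Linnik's device of raising a sum over primes to a high power, go back to Duke and Kowalski~\cite{DK}; see also Lemke Oliver and Smith~\cite{LOS}. The device of discarding the local conditions at the largest primes dividing the twist is taken from~\cite{KPS,KS}. Our treatment of the Tamagawa ratio follows~\cite{CV}. Asymptotic formulae for the number of curves were obtained by Molnar and Voight~\cite{MV} for $\ell=7$, and by Arango-Pi\~neros, Han, Padurariu and Park~\cite{AHPP} for $\ell=5$.

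In Section~\ref{sec:setup}, we parametrise the curves and introduce the pieces, called blocks, into which the families will be cut. Section~\ref{sec:pairing} concerns the Cassels--Tate pairing, and Section~\ref{sec:twists} the ranks of short twists. Section~\ref{sec:lattice} gives the equidistribution of $t$ in a block. In Section~\ref{sec:distribution}, we prove our main theorem for blocks. In Section~\ref{sec:fam}, we deduce Theorems~\ref{theorem:main} and~\ref{theorem:rank}.

\section{The set up}\label{sec:setup}
\subsection{Heights and parametrisations}
Every elliptic curve $E/\Q$ has a unique model $y^2=x^3+Ax+B$ with $A,B\in\Z$ such that no prime satisfies both $p^4\mid A$ and $p^6\mid B$. Its naive height is $H(E)\coloneqq\max\{4|A|^3,27B^2\}$. We write $\Delta_E$ for the discriminant, $\cond(E)$ for the conductor, and $E^d$ for the quadratic twist by $d$.

Fix $\ell\in\{5,7,13\}$. There is a coordinate $t$ on $X_0(\ell)$, with cusps $0$ and $\infty$, such that the isogeny $E\to E'$ attached to $t$ has $j(E)=j_\ell(t)$ and $j(E')=j_\ell(\ell^{12/(\ell-1)}/t)$; see~\cite{Maier}. Here
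\begin{equation}\label{eq:j}
j_\ell(t)=\frac{Q_1(t)F(t)^3}{t}=1728+\frac{Q_2(t)G(t)^2}{t},
\end{equation}
where the polynomials are as follows.
\[
\begin{array}{lll}
\toprule
\ell=5 & Q_1=1 & F=t^2+10t+5\\
 & Q_2=t^2+22t+125 & G=t^2+4t-1\\
\midrule
\ell=7 & Q_1=t^2+13t+49 & F=t^2+5t+1\\
 & Q_2=1 & G=t^4+14t^3+63t^2+70t-7\\
\midrule
\ell=13 & Q_1=t^2+5t+13 & F=t^4+7t^3+20t^2+19t+1\\
 & Q_2=t^2+6t+13 & G=t^6+10t^5+46t^4+108t^3\\
 & & \qquad{}+122t^2+38t-1\\
\bottomrule
\end{array}
\]
None of them has a rational root, so $j_\ell(t)\neq0,1728$ for $t\in\Q^\times$. A curve with invariant $j_\ell(t)$ is
\begin{equation}\label{eq:model}
y^2=x^3-3Q_1Q_2F\,x+2Q_1Q_2^2G.
\end{equation}
Let $E_t:y^2=x^3+Ax+B$ be the twist of~\eqref{eq:model} by a positive rational number for which $A,B\in\Z$ and no prime satisfies both $p^2\mid A$ and $p^3\mid B$. The elliptic curves over $\Q$ with an $\ell$-isogeny are then listed, once for each isogeny, by $E_t^d$ with $t\in\Q^\times$ and $d$ a squarefree integer, and
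\begin{equation}\label{eq:height}
H(E_t^d)=d^6H(E_t).
\end{equation}
We always write $t=a/b$ with $\gcd(a,b)=1$. The degrees in~\eqref{eq:model} give
\begin{equation}\label{eq:cond}
\cond(E_t)\ll H(E_t)\ll\max\{|a|,|b|\}^{24}.
\end{equation}

\subsection{Relating \texorpdfstring{$\Sh$}{Sha} to the Tamagawa ratio}
\begin{lemma}\label{lemma:tamagawa}
For each prime $p\mid ab$ with $p\nmid6\ell$, the curve $E_t$ has multiplicative reduction at $p$, and there is a sign $\epsilon_p(t)$ such that
\[
r_\phi(E_t^d)=\sum_{\substack{p\mid a\\p\nmid6\ell}}\mathbf 1_{\leg dp=\epsilon_p(t)}-\sum_{\substack{p\mid b\\p\nmid6\ell}}\mathbf 1_{\leg dp=\epsilon_p(t)}+O(1).
\]
\end{lemma}
\begin{proof}
Let $E=E_t^d$. The formula of Cassels~\cite{Cassels8}, in the form of~\cite[Lemma~3.1]{CV}, states that $\ell^{r_\phi(E)}\asymp\prod_{p\neq\ell}c_p(E')/c_p(E)$. Each factor is a power of $\ell$. We have $c_p=-v_p(j)$ at a prime of split multiplicative reduction, and $c_p\leq4$ otherwise. As $\ell\geq5$, only the split multiplicative primes contribute.

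The polynomial $Q_1F^3$ is monic of degree $\ell+1$, and its constant term is a power of $\ell$. Hence, for $p\neq\ell$, the invariant $j(E)$ is integral at $p$ unless $p\mid ab$. The pair $(-v_p(j(E)),-v_p(j(E')))$ equals $(v_p(a),\ell v_p(a))$ if $p\mid a$, and $(\ell v_p(b),v_p(b))$ if $p\mid b$. So a split multiplicative prime contributes $\ell$ if it divides $a$, and $\ell^{-1}$ if it divides $b$.

Finally let $p\mid ab$ and $p\nmid6\ell$. Since $v_p(j)<0$, the coefficients of $E_t$ satisfy $3v_p(A)=2v_p(B)$, and by the choice of $E_t$ both sides vanish. Thus $E_t$ has multiplicative reduction, and $E_t^d$ has split multiplicative reduction for exactly one value of $\leg dp$, which is non-zero.
\end{proof}

\begin{lemma}\label{lemma:sha}
We have $|s_\phi(E)-r_\phi(E)|\leq\rank E+2$. In particular,
\[
\dim\Sh(E)[\ell]\geq r_\phi(E)-\rank E-2,\qquad\dim\Sh(E')[\ell]\geq-r_\phi(E)-\rank E-2.
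\]
\end{lemma}
\begin{proof}
The kernel of the surjection $\Sel_\phi(E)\to\Sh(E)[\phi]$ is $E'(\Q)/\phi E(\Q)$. This is a quotient of $E'(\Q)/\ell E'(\Q)$, so it has dimension at most $\rank E+2$. The same holds for $\hat\phi$.
\end{proof}

\subsection{Blocks}
Fix a constant $c_0>0$ and a continuous semi-algebraic function $h:\R^2\to\R$ with $h(\lambda a,\lambda b)=|\lambda|h(a,b)$ and $h(a,b)\asymp\max\{|a|,|b|\}$. Implied constants may depend on $\ell$, $c_0$ and $h$. For a lattice $\Lambda\subseteq\Z^2$ and $Y>0$, put
\[
\Omega(\Lambda,Y)\coloneqq\{(a,b)\in\Lambda:\gcd(a,b)=1,\ ab\neq0,\ h(a,b)\leq Y\}.
\]

\begin{definition}\label{def:block}
A lattice $\Lambda\subseteq\Z^2$ of index $m$ is \emph{admissible} if
\begin{itemize}
\item $\Z^2/\Lambda$ is cyclic,
\item $h\geq c_0\sqrt m$ on $\Lambda\setminus\{0\}$, and
\item for coprime $(a,b)\in\Lambda$, every prime factor of $\gcd(m,ab)$ divides $6\ell$.
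\end{itemize}
Let $0<\eta\leq1$. An \emph{$(N,\eta)$-block} consists of an admissible lattice $\Lambda$, a number $Y\leq N$ with $Y^2\geq mN^\eta$, and a function $X:\Omega(\Lambda,Y)\to[N^\eta,N]$. It defines a random curve $E_{a/b}^d$: we choose $(a,b)$ uniformly in $\Omega(\Lambda,Y)$, and then choose $d$ uniformly among the squarefree integers with $|d|\leq X(a,b)$. We write $\bP$ and $\bE$ for the resulting probability and expectation.
\end{definition}

\section{The Cassels--Tate pairing on quadratic twists}\label{sec:pairing}
In this section we express the change in the Cassels--Tate pairing under a twist as a product of character values.

We call $E/\Q$ an \emph{$S_3$-curve} if $\Gal(\Q(E[2])/\Q)\cong S_3$. Fix such a curve and put $M\coloneqq E[2]$. Write the Weil pairing additively as $(\cdot,\cdot):M\times M\to\F_2$. We identify $M$ with the $2$-torsion of every quadratic twist of $E$. Let $\sgn$ and $\std$ be the Artin representations given by the sign character and the two-dimensional irreducible representation of $S_3$.

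An odd prime $q$ is \emph{silent} if $M$ is unramified at $q$ and $\Frob_q$ has order $3$ on $M$. In that case $H^0(\Q_q,M)=0$, and hence $H^1(\Q_q,M)=0$. For every odd prime $q$ at which $M$ is unramified,
\begin{equation}\label{eq:silent}
\mathbf 1_{q\text{ silent}}=\tfrac13\left(1+\sgn(\Frob_q)-\tr\std(\Frob_q)\right).
\end{equation}

Let $\Sigma$ be a finite set of places containing $2$, $\infty$ and the primes at which $M$ is ramified. Let $T$ be a finite set of primes, disjoint from $\Sigma$, such that $E$ has good reduction outside $\Sigma\cup T$. Put
\[
V(E,T)\coloneqq\{x\in\Sel_2(E):x\text{ is trivial in }H^1(\Q_p,M)\text{ for all }p\in T\}.
\]
This group does not change if silent primes are added to $T$. Its elements are unramified outside $\Sigma$.

\subsection{A four-dimensional representation}
Let $x,y$ be cocycles representing linearly independent elements of $V(E,T)$. The local Kummer images are isotropic, so the class of $x\cup y$ in $H^2(\Q,\F_2)=\mathrm{Br}(\Q)[2]$ is locally trivial, and hence zero. Choose a cochain $\gamma:G_\Q\to\F_2$ with $d\gamma=x\cup y$. Then $\sigma\mapsto(x(\sigma),y(\sigma),\sigma|_M,\gamma(\sigma))$ is a homomorphism from $G_\Q$ to the group $\cG\coloneqq M\times M\times S_3\times\F_2$ with law
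\[
(u,v,g,c)(u',v',g',c')=(u+gu',\ v+gv',\ gg',\ c+c'+(u,gv')).
\]
For $p\notin\Sigma$, the restriction of $\gamma$ to inertia at $p$ is a character. When it is non-trivial, we add to $\gamma$ the quadratic character of conductor $p$. In this way we arrange that $G_\Q\to\cG$ is unramified outside $\Sigma$.

The coordinate $c$ is a homomorphism on the index $4$ subgroup $\cH\coloneqq\{u=0\}$. Define the Artin representation
\[
\pi_{x,y}\coloneqq\Ind_{\cH}^{\cG}(-1)^c.
\]

\begin{lemma}\label{lemma:rep}
Let $\tau\in\{1,\sgn,\std\}$, and let $\chi$ be a character of $G_\Q$ with $\chi^2=1$. Then $\pi_{x,y}\otimes\tau\otimes\chi$ is irreducible and monomial, has dimension at most $8$, and has image of order at most $384$. Its projective image is $M^2\rtimes S_3$, and the field cut out by this image determines the span of $x$ and $y$ in $H^1(\Q,M)$.
\end{lemma}
\begin{proof}
The $S_3$-module $M$ is simple with endomorphism ring $\F_2$, and $H^1(S_3,M)=0$. As $x$ and $y$ are independent, $G_\Q$ therefore surjects onto $M^2\rtimes S_3$. On $\cG_0\coloneqq\{g=1\}$ the commutator is given by the non-degenerate form $(u,v')+(u',v)$ on $M^2$. So the image of $G_\Q$ contains the central element $(0,0,1,1)$, and is all of $\cG$.

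This central element acts on $\pi_{x,y}$ by $-1$. By non-degeneracy, the character of $\pi_{x,y}$ vanishes on $\cG_0$ away from the centre. Since $|\cG_0|=32$, the restriction of $\pi_{x,y}$ to $\cG_0$ is irreducible and faithful. Hence $\pi_{x,y}\otimes\tau$ is irreducible for each irreducible representation $\tau$ of $\cG/\cG_0$. It is induced from $(-1)^c\otimes\tau|_\cH$, which is monomial because $\cH$ surjects onto $S_3$.

An element acting as a scalar on $\pi_{x,y}\otimes\tau$ acts as a scalar on $\pi_{x,y}$. It thus commutes with $\cG_0$, which forces $g=1$ and $u=v=0$. This gives the projective image. Twisting by $\chi$ preserves all these properties, and $|\cG|=192$. Finally, the classes in $H^1(\Q,M)$ that vanish over the field in question form the group $H^1(M^2\rtimes S_3,M)\cong\mathrm{Hom}_{S_3}(M^2,M)$, which is spanned by $x$ and $y$.
\end{proof}

\subsection{Variation of the pairing}
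Write $\langle\cdot,\cdot\rangle_E$ for the Cassels--Tate pairing pulled back to $\Sel_2(E)$, with values in $\frac12\Z/\Z=\F_2$. We use its description in~\cite[Section~12.2]{PS}. Lift $x$ to a cochain $\tilde x:G_\Q\to E[4]$ with $2\tilde x=x$, and choose a $2$-cochain $e$ with values in $\overline\Q^\times$ such that $de=d\tilde x\cup y$. For each place $v$, choose $R_v\in E(\overline\Q_v)$ such that $x=d(2R_v)$ on $G_{\Q_v}$. Then, in additive notation,
\begin{equation}\label{eq:CT}
\langle x,y\rangle_E=\sum_v\inv_v\big((\tilde x-dR_v)\cup y-e\big).
\end{equation}

\begin{lemma}\label{lemma:variation}
Let $m$ be a product of distinct silent primes, and suppose that $m$ is a square in $\Q_v$ for all $v\in\Sigma$. Then $V(E^m,T)=V(E,T)$, and
\[
(-1)^{\langle x,y\rangle_{E^m}}=(-1)^{\langle x,y\rangle_E}\prod_{q\mid m}\tr\pi_{x,y}(\Frob_q).
\]
\end{lemma}
\begin{proof}
We may assume that $T$ contains the primes dividing $m$. The two groups $V$ are then defined by the same local conditions: the curves are isomorphic at the places in $\Sigma$, the condition at $T$ is triviality, and the condition elsewhere is to be unramified.

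Let $\xi:G_\Q\to\F_2$ be the character of $\Q(\sqrt m)$. Identify the points of $E^m$ with those of $E$, so that $\sigma$ acts by $(-1)^{\xi(\sigma)}\sigma$, and write $d'$ for the corresponding coboundary. Then $d'\tilde x=d\tilde x+\xi\cup x$. So in~\eqref{eq:CT} for $E^m$ we may use the same $\tilde x$, together with $e'=e+\xi\cup\gamma$. If $R_v'$ are the points chosen for $E^m$, the local terms of the two pairings differ by the invariant of the $\F_2$-valued cocycle
\[
z_v\coloneqq(dR_v-d'R_v')\cup y+\xi\cup\gamma.
\]

For $v\in\Sigma$, the character $\xi$ is trivial on $G_{\Q_v}$. We take $R'_v=R_v$, and get $z_v=0$.

For $v\notin\Sigma\cup T$, both curves have good reduction and $v$ is odd. As $4R_v$ and $4R_v'$ are $\Q_v$-rational, the points $R_v$ and $R'_v$ are defined over the maximal unramified extension. So $z_v$ is inflated from $\hat\Z$, and its class is trivial.

For $p\in T$, we have $x=dP$ on $G_{\Q_p}$ for some $P\in M$. Take $R_p=R'_p\in E[4]$ with $2R_p=P$. Then $d'R_p=dR_p+\xi\cup P$, so
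\[
z_p=\xi\cup\psi,\qquad\text{where }\psi(\sigma)\coloneqq(P,y(\sigma))+\gamma(\sigma).
\]
Here $d\psi=x\cup y+x\cup y=0$, so $\psi$ is an unramified character of $G_{\Q_p}$. The invariant of $z_p$ is therefore $0$ if $p\nmid m$, and $\psi(\Frob_p)$ if $p\mid m$.

It remains to compute the trace at a prime $q\mid m$. Let $(u,v,g,c)$ be the image of $\Frob_q$, so that $u=gP+P$. It acts on $\cG/\cH=M$ by $P'\mapsto gP'+u$. Since $g$ has order $3$, the only fixed point is $P$. Conjugating by $(P,0,1,0)$ gives $(0,v,g,c+(P,v))$. The formula for an induced character now yields $\tr\pi_{x,y}(\Frob_q)=(-1)^{\psi(\Frob_q)}$.
\end{proof}

\section{Ranks of short quadratic twists}\label{sec:twists}
\subsection{A large sieve}
For $D\geq2$, let $\cR(D)$ be the set of isomorphism classes of irreducible monomial Artin representations of $G_\Q$ that have dimension at most $8$, have image of order at most $384$, and whose ramified primes have product at most $D$. Such a representation factors through a field of bounded degree and of discriminant $\ll D^{384}$. The number of these fields is $\ll D^{O(1)}$ by~\cite{Schmidt}, so $|\cR(D)|\ll D^{O(1)}$.

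For $\pi\in\cR(D)$, let $\lambda_\pi$ be the completely multiplicative function with $\lambda_\pi(p)=\tr\pi(\Frob_p)$ if $p>1000$ and $\pi$ is unramified at $p$, and with $\lambda_\pi(p)=0$ otherwise.

\begin{lemma}\label{lemma:largesieve}
There is an absolute constant $C\geq1$ such that $|\cR(D)|\ll D^C$, and such that for $Z\geq D^C$ and any complex numbers $a_n$,
\[
\sum_{\pi\in\cR(D)}\Big|\sum_{n\leq Z}a_n\lambda_\pi(n)\Big|^2\ll Z(\log Z)^{64}\sum_{n\leq Z}|a_n|^2.
\]
\end{lemma}
\begin{proof}
Put $S(\pi,\pi')\coloneqq\sum_n\lambda_\pi(n)\overline{\lambda_{\pi'}(n)}e^{-n/Z}$. By duality, it suffices to show that $\sum_{\pi'}|S(\pi,\pi')|\ll Z(\log Z)^{64}$ for each $\pi$. With $\sigma=1+1/\log Z$ we have $e^{-n/Z}\leq(Z/n)^\sigma$, so
\[
S(\pi,\pi)\ll Z\prod_{p>1000}(1-64p^{-\sigma})^{-1}\ll Z(\log Z)^{64}.
\]
Let $\pi\neq\pi'$. By Mackey's formula, $\pi\otimes\overline{\pi'}$ is a sum of representations induced from characters. None of these characters is trivial, because $\pi\otimes\overline{\pi'}$ has no invariants. Thus $L(s,\pi\otimes\overline{\pi'})$ is a product of entire Hecke $L$-functions of bounded degree and of conductor $\ll D^{O(1)}$. By the convexity bound~\cite[Chapter~5]{IK}, it is $\ll(D|s|)^{O(1)}$ for $\Re s\geq3/4$. The Dirichlet series of $\lambda_\pi\overline{\lambda_{\pi'}}$ is this $L$-function times an Euler product. In the same half-plane, the factors of that product are $O(1)$ at the ramified primes and at $p\leq1000$, and $1+O(p^{-3/2})$ elsewhere. Mellin inversion gives $S(\pi,\pi')\ll D^{O(1)}Z^{3/4}$. Summing over $\pi'$ proves the lemma for $C$ large enough.
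\end{proof}

\begin{lemma}\label{lemma:primes}
Let $k\geq1$ be an integer, and let $2\leq U\leq N$ satisfy $U^k\geq D^C$. Put
\[
\beta_\pi\coloneqq\sup_{U\leq u\leq N}\frac1u\Big|\sum_{q\leq u}\lambda_\pi(q)\Big|,
\]
where $q$ runs over primes. Then $\sum_{\pi\in\cR(D)}\beta_\pi^{2k}\ll_k(\log N)^{2k+65}$.
\end{lemma}
\begin{proof}
For $U\leq Z\leq2N$ and real $\vartheta$, let $S_\pi(\vartheta)\coloneqq\sum_{q\leq Z}\lambda_\pi(q)\mathrm e(q\vartheta)$, where $\mathrm e(\cdot)$ is the standard character of $\R/\Z$. We can write $S_\pi(\vartheta)^k=\sum_{n\leq Z^k}a_n\lambda_\pi(n)$, with $|a_n|\leq k!$ and $a_n$ independent of $\pi$. Lemma~\ref{lemma:largesieve} gives
\[
\sum_\pi|S_\pi(\vartheta)|^{2k}\ll_kZ^{2k}(\log Z)^{64}.
\]
For every $u\leq Z$, orthogonality gives
\[
\Big|\sum_{q\leq u}\lambda_\pi(q)\Big|\leq\int_0^1|S_\pi(\vartheta)|\min\{Z,\|\vartheta\|^{-1}\}\,d\vartheta.
\]
The weight has integral $O(\log Z)$. By H\"older's inequality, the part of the supremum with $Z/2\leq u\leq Z$ contributes $O_k((\log Z)^{2k+64})$. We finish by summing over dyadic values of $Z$.
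\end{proof}

\subsection{An alternative for the rank}
Given $E$ and $X$, a \emph{set of twists} is a set of the form
\[
\cT=\left\{d\text{ squarefree}:|d|\leq X,\ \leg dp=\epsilon_p\text{ for all }p\mid n_0\right\},
\]
where $n_0\leq X^{1/10}$ is an odd squarefree divisor of $\cond(E)$ and the $\epsilon_p$ are signs. The main case is $n_0=1$. Recall that the number of squarefree $|d|\leq X$ in a reduced class modulo $n$ is
\begin{equation}\label{eq:squarefree}
\frac{2X}{\zeta(2)n}\prod_{p\mid n}\left(1-\frac1{p^2}\right)^{-1}+O(\sqrt X).
\end{equation}

\begin{theorem}\label{theorem:twists}
Let $\alpha,w,\epsilon\in(0,1]$, let $A_0\geq1$, and let $r\geq1$ be an integer. There exist $\delta>0$, and constants $\theta,R>0$ depending only on $\alpha$ and $\epsilon$, with the following property. For every sufficiently large $N$, there is a set $\cK$ of at most $N^w$ quadratic fields such that, for every $S_3$-curve $E$ with $\Q(\sqrt{\Delta_E})\notin\cK$ and every set of twists $\cT$ with $N^\alpha\leq X\leq N$, the following hold.
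\begin{enumerate}
\item\label{Tshort} If $\cond(E)\leq N^{A_0}$, then
\[
\left|\left\{d\in\cT:\rank E^d\geq r,\ |\Sh(E^d)[2]|<N^\delta\right\}\right|\leq\left(\frac2{2^r-1}+\epsilon\right)|\cT|.
\]
\item\label{Tlong} If $\cond(E)\leq N^\theta$, then $|\{d\in\cT:\rank E^d>R\}|\leq\epsilon|\cT|$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\eta_0>0$ be small in terms of $\alpha$ and $\epsilon$, let $\theta\coloneqq\eta_0/(4C)$, and let $0<\eta_1<\eta_0$ be small in terms of $\theta$ and $\epsilon$. Put $U\coloneqq N^{\eta_0}$. We prove the two parts together, using the parameters
\[
\begin{array}{llll}
\text{in case~\eqref{Tshort}:} & y_0=N, & D=2N^{A_0+1}, & k=\lceil C(A_0+2)/\eta_0\rceil;\\[2pt]
\text{in case~\eqref{Tlong}:} & y_0=N^{\eta_1}, & D=2N^{2\theta}, & k=1.
\end{array}
\]
In both cases $U^k\geq D^C$. We set $\delta\coloneqq w/(16k)$, with $k$ as in case~\eqref{Tshort}.

\smallskip
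\emph{Step 1: the exceptional fields.}
We attach a quadratic field to some of the $\pi\in\cR(D)$. To a quadratic character we attach the field that it cuts out. If the projective image of $\pi$ has quotient $S_3$ by its largest normal $2$-subgroup, we attach the quadratic subfield of the resulting $S_3$-extension. For a quadratic field $K$, let $B(K)$ be the sum of $\beta_\pi^{2k}$ over the $\pi$ attached to $K$. By Lemma~\ref{lemma:primes}, at most $N^w/2$ fields have $B(K)>N^{-w/2}$. Let $\cK$ consist of the fields that are exceptional in this sense for either choice of parameters. From now on $K=\Q(\sqrt{\Delta_E})$, so that
\begin{equation}\label{eq:B}
B(K)\leq N^{-w/2}.
\end{equation}

\smallskip
\emph{Step 2: finding a silent prime.}
Let $\cQ$ be the set of silent primes $q>U$ that do not divide $\cond(E)$. Both $\sgn$ and $\std$ are attached to $K$. By~\eqref{eq:silent},~\eqref{eq:B} and partial summation,
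\[
\sum_{q\in\cQ,\ q\leq N^{\alpha/2}}\frac1q=\frac13\log\frac{\alpha}{2\eta_0}+o(1).
\]
By~\eqref{eq:squarefree}, each class modulo $n_0$ that meets $\cT$ contains $\asymp X/n_0$ elements of $\cT$. An upper bound sieve in each class shows that the proportion of $d\in\cT$ with no prime factor in $\cQ$ is $O((\eta_0/\alpha)^{1/3})$. This is at most $\epsilon/4$ by the choice of $\eta_0$. We discard these $d$.

Let $d^\flat$ be the product of the primes $p\leq y_0$ dividing $d$. In case~\eqref{Tlong}, the mean of $\log d^\flat$ over $\cT$ is $\ll\sum_{p\leq y_0}(\log p)/p\ll\eta_1\log N$. So the proportion of $d$ with $d^\flat>N^\theta$ is $O(\eta_1/\theta)\leq\epsilon/4$, and we discard these too. Let $\cT^*$ be the set of remaining $d$.

Write each $d\in\cT^*$ as $d_0q$, where $q$ is the largest prime of $\cQ$ dividing $d$. Fix $d_0$. Let $\Sigma$ consist of $\infty$ and the primes dividing $2\cond(E)d_0^\flat$. The product of these primes is at most $D$. Let $T_0$ be the set of the other primes dividing $d_0$. There are $2^{|\Sigma|}=N^{o(1)}$ characters $\chi$ that satisfy $\chi^2=1$ and are unramified outside $\Sigma$. We sort the primes $q$ into \emph{cells} according to the values of all these characters at $q$. The conditions modulo $n_0$ depend only on these values. So a cell $\mathcal C$ consists of all silent primes $q\nmid2\cond(E)d_0$ that have prescribed values $\chi(q)$ and lie in a certain subinterval of $(U,X/|d_0|]$.

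\smallskip
\emph{Step 3: the kernel of the pairing.}
Fix a cell $\mathcal C$ and a prime $q_0\in\mathcal C$. For every other $q\in\mathcal C$, the product $qq_0$ is a square at all places in $\Sigma$. We apply Lemma~\ref{lemma:variation} to the curve $E^{d_0q_0}$, with $T=T_0\cup\{q_0\}$ and $m=qq_0$. It shows that $V\coloneqq V(E^{d_0q},T)$ is independent of $q\in\mathcal C$. For independent $x,y\in V$, it also shows that $(-1)^{\langle x,y\rangle}$, computed on $E^{d_0q}$, equals $\tr\pi_{x,y}(\Frob_q)$ up to a sign that does not depend on $q$.

In case~\eqref{Tlong}, put $W\coloneqq V$. In case~\eqref{Tshort}, put $W\coloneqq V$ if $|V|\leq N^{2\delta}$, and otherwise choose a subspace $W\subseteq V$ with $N^{2\delta}/2<|W|\leq N^{2\delta}$. For $d=d_0q$, let $W_d$ be the kernel of the restriction of $\langle\cdot,\cdot\rangle_{E^d}$ to $W$. Then
\[
|W_d|=\frac1{|W|}\sum_{x,y\in W}(-1)^{\langle x,y\rangle_{E^d}}.
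\]
Fewer than $3|W|$ of the pairs $(x,y)$ are linearly dependent. Writing $\sum'$ for a sum over independent pairs, we obtain
\begin{equation}\label{eq:firstmoment}
\sum_{q\in\mathcal C}|W_{d_0q}|\leq3|\mathcal C|+\frac1{|W|}\sideset{}{'}\sum_{x,y}\Big|\sum_{q\in\mathcal C}\tr\pi_{x,y}(\Frob_q)\Big|.
\end{equation}

We detect membership of $\mathcal C$ by~\eqref{eq:silent} and the characters $\chi$. Only $O(1)$ primes $q>U$ divide $2\cond(E)d_0$. So the last term of~\eqref{eq:firstmoment} is
\[
\ll|W|+\frac X{|d_0|}\max_{\tau,\chi}\frac1{|W|}\sideset{}{'}\sum_{x,y}\beta_{\pi_{x,y}\otimes\tau\otimes\chi},
\]
where $\tau\in\{1,\sgn,\std\}$. By Lemma~\ref{lemma:rep}, these representations lie in $\cR(D)$ and are attached to $K$. For fixed $\tau$ and $\chi$, each occurs at most six times, since a plane over $\F_2$ has six ordered bases. By H\"older's inequality, the last display is
\[
\ll|W|+\frac X{|d_0|}|W|^{1-\frac1k}B(K)^{\frac1{2k}}.
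\]

In both cases~\eqref{eq:B} gives $|W|^{1-1/k}B(K)^{1/(2k)}\leq N^{-w/(8k)}$. We also have $|W|\ll U^{1/2}$. In case~\eqref{Tshort} this holds because $2\delta\leq\eta_0/8$. In case~\eqref{Tlong} it holds because $(|W|-1)(|W|-2)\leq6|\cR(D)|\ll U$. Since $X/|d_0|\geq U$, the last term of~\eqref{eq:firstmoment} is $\ll N^{-c}X/|d_0|$ for some fixed $c>0$. We sum over the $N^{o(1)}$ cells and over $d_0$, and note that $|\cT|\geq XN^{-o(1)}$. This gives
\[
\sum_{d\in\cT^*}(|W_d|-1)\leq(2+o(1))|\cT|.
\]
Hence, for every fixed $r'\geq1$ and large $N$,
\begin{equation}\label{eq:markov}
|\{d\in\cT^*:\dim W_d\geq r'\}|\leq\left(\frac2{2^{r'}-1}+\frac\epsilon4\right)|\cT|.
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
Let $I_d$ be the image of $E^d(\Q)/2E^d(\Q)$ in $\Sel_2(E^d)$. It has dimension $\rank E^d$, and it is the kernel of the map to $\Sh(E^d)[2]$. The pairing factors through $\Sh$, so $I_d\cap W\subseteq W_d$. Therefore
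\begin{equation}\label{eq:twobounds}
\rank E^d\leq\dim W_d+\dim(\Sel_2(E^d)/W),\qquad|\Sh(E^d)[2]|\geq\frac{|W|}{|W_d|}.
\end{equation}

In case~\eqref{Tshort}, the set $T_0$ is empty, so $V=\Sel_2(E^d)$. Suppose that $\dim W_d<r$. If $W=V$, then $\rank E^d<r$. If not, then $|\Sh(E^d)[2]|\geq2^{-r}N^{2\delta}\geq N^\delta$. So~\eqref{Tshort} follows from~\eqref{eq:markov} with $r'=r$.

In case~\eqref{Tlong}, we have $|T_0|\leq1/\eta_1$, and the Kummer image at an odd prime has dimension at most $2$. So $W$ has codimension at most $2/\eta_1$ in $\Sel_2(E^d)$. Choose $r'$ with $2/(2^{r'}-1)\leq\epsilon/4$. Then~\eqref{eq:markov} and~\eqref{eq:twobounds} give~\eqref{Tlong} with $R=r'+2/\eta_1$.
\end{proof}

\section{Lattice point counting}\label{sec:lattice}
We now show that $t$ is equidistributed in congruence classes within a block. It will follow that Theorem~\ref{theorem:twists} applies to almost every $E_t$. Throughout, we work in an $(N,\eta)$-block, and implied constants may depend on $\eta$. Let $g$ be the multiplicative function on squarefree integers with $g(p)=1/(p+1)$.

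\subsection{Congruence classes}
\begin{lemma}\label{lemma:equi}
We have $|\Omega(\Lambda,Y)|\asymp\frac{Y^2}m\prod_{p\mid m}\frac p{p+1}$. If $n$ is squarefree and coprime to $m$, then every $t_0\in\PP^1(\Z/n\Z)$ satisfies
\[
\bP\big([a:b]\equiv t_0\bmod n\big)=g(n)+O(N^{-\eta/3}).
\]
\end{lemma}
\begin{proof}
Put $Z\coloneqq Y/\sqrt m\geq N^{\eta/2}$, and let $v_0$ be the area of $\{h\leq1\}$. Let $\Lambda'$ be the lattice of index $n$ defined by $t_0$. For squarefree $k$, put $k'\coloneqq k/\gcd(k,m)$. The lattice $\Lambda\cap\Lambda'\cap k\Z^2$ has index $k^2mn/\gcd(k,mn)$ in $\Z^2$. It is contained in $k'\Lambda$, so $h\geq c_0k'\sqrt m$ on its non-zero vectors. Thus it has no non-zero vector with $h\leq Y$ unless $k'\leq Z/c_0$. In that case Davenport's lemma~\cite{Davenport}, applied in a reduced basis, shows that the number of such vectors is
\[
\frac{v_0Z^2\gcd(k,mn)}{k^2n}+O\left(\frac Z{k'}\right).
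\]
Multiply by $\mu(k)$, sum over $k$, and complete the sum in the main term. The number of $(a,b)\in\Omega(\Lambda,Y)$ in the class $t_0$ is then seen to be
\[
\frac{v_0Z^2}{\zeta(2)}\,g(n)\prod_{p\mid m}\frac p{p+1}+O\big(2^{\omega(m)}Z\log Z\big).
\]
Since $m\leq N^2$, the case $n=1$ gives the first assertion, and dividing by it gives the second.
\end{proof}

\subsection{The \texorpdfstring{$2$}{2}-division field}
\begin{lemma}\label{lemma:generic}
The probability that $E_t$ has a rational point of order $2$ is $O(N^{-\eta/30})$. Uniformly over the classes in $\Q^\times/\Q^{\times2}$, the probability that $\Delta_{E_t}$ lies in a given class is $O(N^{-\eta/30})$.
\end{lemma}
\begin{proof}
Let $\cP$ consist of all but $O(\log N)$ of the primes up to $N^{\eta/20}$, and assume that none of them divides $m$. Suppose that $S_p\subseteq\PP^1(\F_p)$ has density at least $1/4$ for each $p\in\cP$. By Lemma~\ref{lemma:equi},
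\[
\bE\Big[\Big(\sum_{p\in\cP}\big(\mathbf 1_{t\in S_p}-|S_p|g(p)\big)\Big)^2\Big]\ll|\cP|+N^{\eta/5-\eta/3}.
\]
So $t$ avoids every $S_p$ with probability $\ll1/|\cP|\ll N^{-\eta/20}\log N$.

The cubic in~\eqref{eq:model} is irreducible over $\overline\Q(t)$, as $X_0(2\ell)$ is geometrically irreducible. Its discriminant is $j_\ell(t)-1728$ up to squares, and this has odd order at $t=0$. So its geometric Galois group is $S_3$. By the Chebotarev density theorem for function fields, for large $p$ the cubic is irreducible over $\F_p$ for $p/3+O(\sqrt p)$ values of $t\in\F_p$. If $E_t$ has a rational point of order $2$, then $t$ avoids these values. This proves the first assertion.

Now let the square class be represented by a squarefree integer $\Delta$. By~\eqref{eq:cond}, we may assume that $|\Delta|\ll N^{24}$. For $p\mid ab$ with $p\nmid6\ell$, the proof of Lemma~\ref{lemma:tamagawa} gives $v_p(\Delta_{E_t})\equiv v_p(ab)\bmod2$. So if $\Delta_{E_t}$ is in the given class, then $ab\Delta'$ is a square for one of the $N^{o(1)}$ integers $\Delta'$ dividing $6\ell\Delta$. For $p\nmid6\ell\Delta$, this excludes the $(p-1)/2$ classes with $\leg{ab\Delta'}p=-1$. Summing over $\Delta'$ proves the second assertion.
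\end{proof}

\section{The distribution of the Tate--Shafarevich group}\label{sec:distribution}
In this section $\eta$ is fixed, and all estimates are uniform over $(N,\eta)$-blocks. The first two results are the analogues for blocks of~\cite[Theorems~5.1 and~5.2]{CV}.

\subsection{A central limit theorem}
\begin{proposition}\label{prop:clt}
As $N\to\infty$, the distribution of $r_\phi(E_t^d)/\sqrt{\log\log N}$ tends to a standard Gaussian.
\end{proposition}
\begin{proof}
For $p\nmid6\ell$, let $Z_p\in\{-1,0,1\}$ be the contribution of $p$ in Lemma~\ref{lemma:tamagawa}. As $\Lambda$ is admissible, $Z_p=0$ when $p\mid m$. Define $z$ by $\log z=(\log N)(\log\log N)^{-1/3}$, and let $\cP$ be the set of primes $p\leq z$ with $p\nmid6\ell m$. Since $ab\ll N^2$,
\[
r_\phi(E_t^d)=\sum_{p\in\cP}Z_p+O\big((\log\log N)^{1/3}\big).
\]
Let $n$ be a product of distinct primes in $\cP$, and let $s_p\in\{\pm1\}$ for $p\mid n$. The event that $Z_p=s_p$ for all $p\mid n$ prescribes the class of $t$ modulo $n$ and, given $t$, the symbols $\leg dp$. By Lemma~\ref{lemma:equi} and~\eqref{eq:squarefree}, it has probability
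\[
\prod_{p\mid n}\frac p{2(p+1)^2}+O(nN^{-\eta/3}).
\]
Let $Z_p'$ be independent random variables that take each of the values $\pm1$ with probability $p/(2(p+1)^2)$, and are $0$ otherwise. Expanding powers, we see that the $k$-th moments of $\sum_{\cP}Z_p$ and $\sum_{\cP}Z'_p$ differ by $O_k(z^{2k}N^{-\eta/3})=o(1)$. The second sum has mean $0$. Its variance is $\log\log N+O(\log\log\log N)$, because $\sum_{p\mid m}1/p\ll\log\log\log N$. Its summands are independent and bounded, so its normalised moments tend to those of a standard Gaussian. The method of moments completes the proof.
\end{proof}

\subsection{A multiplicative average}
\begin{lemma}\label{lemma:average}
For fixed $u>1>v>0$, we have $\bE[u^{\omega(a)}v^{\omega(b)}]\geq(\log N)^{u+v-2-o(1)}$.
\end{lemma}
\begin{proof}
Let $n\leq N^{\eta/20}$ be squarefree and coprime to $m$. Let $z$ be a sufficiently small fixed power of $N$, and let $\cP$ be any set of primes $p\leq z$ with $p\nmid mn$. We apply the fundamental lemma of the sieve~\cite[Lemma~6.3]{IK} with level $N^{\eta/10}$, and bound the remainders by Lemma~\ref{lemma:equi}. This gives
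\[
\bP\big(n\mid a,\ p\nmid b\text{ for all }p\in\cP\big)\gg g(n)\prod_{p\in\cP}(1-g(p)).
\]
Now choose $\cP$ at random, including each eligible prime independently with probability $1-v$, and average this inequality. If $n\mid a$, then $b$ has only $O(1)$ prime factors that exceed $z$ or divide $mn$. Hence
\[
\bE\big[\mathbf 1_{n\mid a}v^{\omega(b)}\big]\gg g(n)\prod_{p\leq z}\big(1-(1-v)g(p)\big)\gg g(n)(\log N)^{v-1}.
\]
We have $u^{\omega(a)}=\sum_{n\mid a}\mu(n)^2(u-1)^{\omega(n)}$. The lemma follows, since
\[
\sum_{\substack{n\leq N^{\eta/20}\\\gcd(n,m)=1}}\mu(n)^2(u-1)^{\omega(n)}g(n)\gg(\log N)^{u-1}\prod_{p\mid m}\left(1+\frac up\right)^{-1}=(\log N)^{u-1-o(1)}.\qedhere
\]
\end{proof}

\subsection{Main theorem}
\begin{theorem}\label{theorem:blocks}
Let $\ell\in\{5,7,13\}$, let $\eta,\alpha,\epsilon\in(0,1]$, and let $r\geq1$ be an integer. There exist $\delta>0$, and constants $\theta_0,R>0$ depending only on $\alpha$ and $\epsilon$, such that the random curve $E=E_t^d$ of any $(N,\eta)$-block satisfies the following for all sufficiently large $N$.
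\begin{enumerate}
\item\label{Bshort} We have $\bP\big(\rank E\geq r,\ |\Sh(E)[2]|<N^\delta\big)\leq\dfrac2{2^r-1}+\epsilon$.
\item\label{Blong} If $Y\leq N^{\theta_0}$ and $X\geq N^\alpha$ on $\Omega(\Lambda,Y)$, then $\bP(\rank E>R)\leq\epsilon$.
\item\label{Bav} Under the assumptions of~\eqref{Blong}, for every fixed $k>0$ we have
\[
\bE\big[|\Sh(E)[\ell]|^k\big]\geq(\log N)^{\rho(k)-o(1)}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
We apply Theorem~\ref{theorem:twists} with $w=\eta/60$, with $A_0=25$, and with $\epsilon/2$ in place of $\epsilon$. For~\eqref{Bshort} we use $\eta$ in place of $\alpha$. Call $t$ exceptional if $E_t$ is not an $S_3$-curve or if $\Q(\sqrt{\Delta_{E_t}})\in\cK$. By Lemma~\ref{lemma:generic}, this happens with probability $O(N^{-\eta/60})$. In view of~\eqref{eq:cond}, part~\eqref{Bshort} follows from Theorem~\ref{theorem:twists}\eqref{Tshort}. Taking $\theta_0=\min\{\theta,\alpha\}/25$, part~\eqref{Blong} follows in the same way from Theorem~\ref{theorem:twists}\eqref{Tlong}.

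For~\eqref{Bav}, fix a non-exceptional $t$. Let $n_0$ be the product of the primes $p\mid ab$ with $p\nmid6\ell$. It divides $\cond(E_t)$, and $n_0\leq X^{1/10}$ because $ab\ll N^{2\theta_0}$. Each of the $2^{\omega(n_0)}$ choices of signs gives a set of twists $\cT$. By~\eqref{eq:squarefree}, it contains a proportion $\gg2^{-\omega(n_0)}/\log\log N$ of the squarefree $|d|\leq X$. By Theorem~\ref{theorem:twists}\eqref{Tlong} and Lemma~\ref{lemma:sha}, at least half of the $d\in\cT$ satisfy $|\Sh(E_t^d)[\ell]|\gg\ell^{r_\phi(E_t^d)}$. Summing over the signs with the help of Lemma~\ref{lemma:tamagawa}, we find that
\[
\bE\big[|\Sh(E)[\ell]|^k\ \big|\ t\big]\gg\frac{u^{\omega(a)}v^{\omega(b)}}{\log\log N},\qquad\text{where }u=\frac{1+\ell^k}2,\quad v=\frac{1+\ell^{-k}}2.
\]
Since $u^{\omega(a)}=N^{o(1)}$, the exceptional $t$ contribute $o(1)$ to $\bE[u^{\omega(a)}v^{\omega(b)}]$. As $u+v-2=\rho(k)>0$, the result follows from Lemma~\ref{lemma:average}.
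\end{proof}

\section{Families of elliptic curves}\label{sec:fam}
It remains to cut our families into blocks. By a mixture of blocks we mean an average of their probability measures.

\subsection{All curves with a \texorpdfstring{$5$}{5}-isogeny or a \texorpdfstring{$7$}{7}-isogeny}
Let $\ell\in\{5,7\}$. Let $A(a,b)$ and $B(a,b)$ be the forms of degrees $4$ and $6$ obtained by homogenising the coefficients of~\eqref{eq:model}. Let $Q(a,b)$ be the positive definite form obtained from $Q_1Q_2$. Put
\[
h\coloneqq\max\{4|A|^3,27B^2\}^{1/12},\qquad e\coloneqq\max\{f\in\Z:f^2\mid A,\ f^3\mid B\}.
\]
The forms $A$ and $B$ have no common real zero, so $h\asymp\max\{|a|,|b|\}$. We have $H(E_t)=h^{12}/e^6$. By~\eqref{eq:height}, the curve $E_t^d$ lies in $\cS(N)$ if and only if
\[
|d|\leq X(a,b)\coloneqq N^{1/6}\frac{e(a,b)}{h(a,b)^2}.
\]
Set $(\kappa,\chi_\ell)\coloneqq(2,\leg{-4}{\cdot})$ if $\ell=5$, and $(\kappa,\chi_\ell)\coloneqq(3,\leg{-3}{\cdot})$ if $\ell=7$.

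\begin{lemma}\label{lemma:defect}
There is a choice of $c_0$ with the following property. For every $f\geq1$, the set of coprime $(a,b)$ with $f\mid e(a,b)$ is the disjoint union of the sets of coprime vectors in $\nu(f)$ admissible lattices, each of index $m\asymp f^\kappa$. Here
\[
\nu(f)\ll\prod_{p\mid f,\ p\nmid6\ell}(1+\chi_\ell(p)).
\]
If $\gcd(f,6\ell)=1$, then $\nu(f)$ equals this product and $m=f^\kappa$.
\end{lemma}
\begin{proof}
Let $p^i$ exactly divide $f$, with $i\geq1$. Suppose first that $p\nmid6\ell$. If $p\mid ab$, then $p\nmid A$, and in particular $p\nmid Q$. If $p\nmid ab$, then~\eqref{eq:j} shows that $p$ does not divide both $Q_1F$ and $Q_2G$. It follows that $v_p(e)=\lfloor v_p(Q)/\kappa\rfloor$ in all cases. So $p^i\mid e$ holds on exactly $1+\chi_\ell(p)$ classes in $\PP^1(\Z/p^{\kappa i}\Z)$, and $p\nmid ab$ on these classes.

Now let $p\mid6\ell$. The polynomials $Q$, $F$ and $G$ are pairwise coprime, and $Q$ has simple roots. Near a root of $Q$ in $\PP^1(\Q_p)$, the valuations of $F$ and $G$ are constant. Away from these roots, $v_p(e)$ is bounded. So for large $i$, the condition $p^i\mid e$ defines one disc of radius $p^{-\kappa i+O(1)}$ about each root. For each of the finitely many other $i$, it is a congruence condition. In either case it defines $O(1)$ classes modulo $p^{\kappa i+O(1)}$, on which $v_p(Q)\geq\kappa i-O(1)$.

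The Chinese remainder theorem now gives the required classes in $\PP^1(\Z/m\Z)$. The class $[a_0:b_0]$ consists of the coprime vectors in the lattice $\Z(a_0,b_0)+m\Z^2$. On this whole lattice, $Q$ is divisible by a fixed integer of size $\gg m$. As $Q$ is definite, we get $h^2\gg Q\gg m$ on its non-zero vectors.
\end{proof}

\begin{proposition}\label{prop:mixture}
Let $0<\eta\leq1/15$ and $0<\theta\leq1/20$. For all sufficiently large $N$, the uniform probability measure on $\cS(N)$
\begin{enumerate}
\item\label{Pall} is within total variation distance $O(\eta)$ of a mixture of $(N,\eta)$-blocks, where the implied constant depends only on $\ell$;
\item\label{Psmall} is at least $c(\theta)>0$ times a mixture of $(N,\theta/2)$-blocks with $Y\leq N^\theta$ and $X\geq N^{1/15}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use the function $X$ defined above in all blocks, so we only need to compare the distributions of $(a,b)$. In $\cS(N)$, a coprime pair with $ab\neq0$ and $X(a,b)\geq1$ is weighted by the number of squarefree $|d|\leq X$. This number is $\asymp X$, and it is $(2/\zeta(2)+o(1))X$ when $X\geq N^\eta$. Let $\cM$ be the sum of $e/h^2$ over all these pairs. They satisfy $e^\kappa\ll h^2\leq N^{1/6}e$, so $e\ll N^{1/6}$.

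We use the identity
\[
\frac e{h^2}=\sum_{f\mid e}\varphi(f)\int_h^\infty\frac{2\,dY}{Y^3}.
\]
It writes the weight $e/h^2$ as a superposition of the uniform measures on the sets $\Omega(\Lambda,Y)$, where $\Lambda$ runs over the lattices of Lemma~\ref{lemma:defect}. Such a set is empty unless $Y\geq c_0\sqrt m$, and it always has $O(Y^2/m)$ elements. So the mass of the triple $(f,\Lambda,Y)$ is
\[
2\varphi(f)|\Omega(\Lambda,Y)|\frac{dY}{Y^3}\ll f^{1-\kappa}\frac{dY}Y.
\]
Moreover, Lemma~\ref{lemma:defect} gives $\sum_{f\ll N^{1/6}}\nu(f)f^{1-\kappa}\ll(\log N)^{3-\kappa}$.

Call a triple good if $mN^\eta\leq Y^2\leq fN^{1/6-\eta}$. A good triple has $f\ll N^{1/6}$ and $Y\leq N$, and it satisfies $N^\eta\leq N^{1/6}f/Y^2\leq X\leq N^{1/6}$ on $\Omega(\Lambda,Y)$. It therefore defines an $(N,\eta)$-block. The good triples have total mass $O((\log N)^{4-\kappa})$. The triples with $Y^2<mN^\eta$, and those with $fN^{1/6-\eta}<Y^2\leq fN^{1/6+\eta}$, contribute $O(\eta(\log N)^{4-\kappa})$ to $\cM$. The triples with $Y^2>fN^{1/6+\eta}$ give to a pair with $X\geq1$ a weight of at most
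\[
\sum_{f\mid e}N^{-1/6-\eta}\ll N^{-\eta/2}\frac e{h^2},
\]
so they contribute $o(\cM)$. In particular, $\cM\ll(\log N)^{4-\kappa}$.

Next consider the triples with $\gcd(f,6\ell)=1$, $f\leq N^{\theta/10}$ and $N^{\theta/2}\leq Y\leq N^\theta$. They define $(N,\theta/2)$-blocks on which $X\geq N^{1/6-2\theta}\geq N^{1/15}$. By Lemma~\ref{lemma:equi}, their total mass is
\[
\gg_\theta\log N\sum_{\substack{f\leq N^{\theta/10}\\\gcd(f,6\ell)=1}}\frac{\varphi(f)}{f^\kappa}\prod_{p\mid f}\frac{p(1+\chi_\ell(p))}{p+1}\gg_\theta(\log N)^{4-\kappa}.
\]
This proves~\eqref{Psmall}. Taking $\theta=1/20$, it also shows that $\cM\asymp(\log N)^{4-\kappa}$. So the good triples carry a proportion $1-O(\eta)$ of $\cM$, which proves~\eqref{Pall}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:rank}]
Combine Proposition~\ref{prop:mixture}\eqref{Pall} with Proposition~\ref{prop:clt} and Theorem~\ref{theorem:blocks}\eqref{Bshort}, both of which are uniform over $(N,\eta)$-blocks. For the first assertion let $\eta\to0$. For the second, take $\eta$ small in terms of $\epsilon$.
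\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
For~\eqref{Mall}, fix $r$ and $\epsilon$, and let $\delta$ be given by Theorem~\ref{theorem:rank}. Outside a proportion $2/(2^r-1)+\epsilon+o(1)$ of $\cS(N)$, either $|\Sh(E)[2]|\geq N^\delta$ or $\rank E<r$. In the first case the required bound holds for $E$. In the second case, Lemma~\ref{lemma:sha} shows that it holds for $E$ if $r_\phi(E)\geq z\sqrt{\log\log N}+r+2$, and for $E'$ if $-r_\phi(E)$ satisfies this inequality. These two conditions on $r_\phi$ are disjoint, and by Theorem~\ref{theorem:rank} each holds for a proportion $1-\Phi(z)+o(1)$. Now let $r\to\infty$ and $\epsilon\to0$.

For~\eqref{Mpos} and~\eqref{Mav}, apply Theorem~\ref{theorem:blocks} with $\alpha=1/15$ and $\epsilon=(1-\Phi(z))/2$, taking $z=1$ for~\eqref{Mav}. Since $\theta_0$ does not depend on $\eta$, we may put $\theta=\min\{\theta_0,1/20\}$ and $\eta=\theta/2$. Consider any block occurring in Proposition~\ref{prop:mixture}\eqref{Psmall}. By Proposition~\ref{prop:clt} and Theorem~\ref{theorem:blocks}\eqref{Blong}, we have both $\rank E\leq R$ and $r_\phi(E)\geq z\sqrt{\log\log N}+R+2$ with probability at least $\epsilon-o(1)$. Together with Lemma~\ref{lemma:sha}, this gives~\eqref{Mpos}. Applying Theorem~\ref{theorem:blocks}\eqref{Bav} to the same blocks gives~\eqref{Mav}.
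\end{proof}

\subsection{Families with a \texorpdfstring{$13$}{13}-isogeny}\label{subsec:13}
For $\ell=13$ we let $t$ and $d$ vary in a box. Given $\gamma>0$, put
\[
\cS_\gamma(N)\coloneqq\left\{E_{a/b}^d:1\leq|a|,|b|\leq N^\gamma,\ \gcd(a,b)=1,\ |d|\leq N,\ d\text{ squarefree}\right\}.
\]
The following result also holds for $\ell=5$ and $\ell=7$, with the same proof.

\begin{theorem}\label{theorem:13}
Let $\ell=13$. For every $\gamma>0$, Theorem~\ref{theorem:main}\eqref{Mall} and Theorem~\ref{theorem:rank} hold with $\cS_\gamma(N)$ in place of $\cS(N)$. Given $\epsilon>0$, for all sufficiently small $\gamma>0$, Theorem~\ref{theorem:main}\eqref{Mav} holds for $\cS_\gamma(N)$, and every $z\in\R$ satisfies
\[
\limsup_{N\to\infty}\left|\frac{\left|\left\{E\in\cS_\gamma(N):s_\phi(E)\leq z\sqrt{\log\log N}\right\}\right|}{|\cS_\gamma(N)|}-\Phi(z)\right|\leq\epsilon.
\]
\end{theorem}
\begin{proof}
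Take $h=\max\{|a|,|b|\}$, $\Lambda=\Z^2$, $Y=N^\gamma$ and $X=N$. The uniform measure on $\cS_\gamma(N)$ is then that of an $(N',\eta)$-block, with $N'=N^{\max\{1,\gamma\}}$ and $\eta=\min\{\gamma,1/\gamma\}$. Proposition~\ref{prop:clt} and Theorem~\ref{theorem:blocks}\eqref{Bshort} give the analogue of Theorem~\ref{theorem:rank}, and Theorem~\ref{theorem:main}\eqref{Mall} follows from it as before. Now let $\theta_0$ be given by Theorem~\ref{theorem:blocks} with $\alpha=1$, and suppose that $\gamma\leq\theta_0$. Then Theorem~\ref{theorem:blocks}\eqref{Bav} gives the bound on the moments. The last assertion follows from Theorem~\ref{theorem:blocks}\eqref{Blong}, Lemma~\ref{lemma:sha} and Proposition~\ref{prop:clt}.
\end{proof}

\end{document}
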